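\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\Kn}{\mathrm{Kn}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\jx}{\langle x_3\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\sz}[1]{[\![#1]\!]}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}

\begin{document}
\title{Flow through an Orifice in the Boltzmann Theory\\ and the Laws of Knudsen and Sampson}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A gas flowing between two reservoirs through a hole $S$ in a plane wall $\Sigma=\{x_3=0\}\setminus S$ is described by the steady problem
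\begin{align}
v\cdot\nabla_xF&=Q(F,F), && x\in\R^3\setminus\Sigma,\label{bolt}\\
F(x,v)&=\mu_\pm(v)\int_{\pm v_3'<0}F(x,v')|v_3'|\,dv', && x\in\Sigma_\pm,\ \pm v_3>0,\label{wall}\\
F(x,v)&\to M_\pm(v), && |x|\to\infty,\ \pm x_3>0,\label{far}
\end{align}
where $\Sigma_\pm$ are the two faces of the wall and $M_\pm$ are different Maxwellians at rest. For hard spheres we construct a non-negative solution whenever the Reynolds number is small, with a threshold independent of the Knudsen number $\Kn$ and of the shape of the hole. For large $\Kn$ this allows any finite ratio of pressures and of temperatures, and we prove that Knudsen's effusion law holds with an error $O(1/\Kn)$. As $\Kn\to0$, the isothermal solutions converge to Heywood's Navier--Stokes flow with prescribed pressure drop, and we recover Sampson's law.
\end{abstract}

\tableofcontents

\section{Introduction and notation}

When two vessels at different pressures are separated by a thin wall with a hole, gas flows through the hole at a rate which depends on the ratio $\Kn$ of the mean free path to the size of the hole. The rate is explicit at the two ends of the range. For $\Kn\gg1$, Knudsen \cite{Kn} argued that the molecules reach the hole from each side with the Maxwellian distribution of that side. For $\Kn\ll1$ and slow flow, Sampson \cite{Sa} solved the Stokes equations: a circular hole of radius $R$ lets through the volume $R^3\Delta p/(3\eta)$ per unit time, where $\eta$ is the viscosity. The transition was measured by Liepmann \cite{Li}, formal corrections to Knudsen's formula were computed by Narasimha \cite{Na} and Willis \cite{Wi}, and the problem has become a standard one in rarefied gas dynamics \cite{SS}. Its fluid version has had a rigorous theory since the work of Heywood \cite{He}; see also \cite{BP,Ga}. For the nonlinear Boltzmann equation we know of no existence theorem, at any Knudsen number.

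Steady solutions near one Maxwellian are well understood in bounded domains \cite{EGKM,EGKM2}. Outside a bounded body they were constructed by Ukai and Asano \cite{UA} and by Esposito, Guo and Marra \cite{EGM} for a gas moving at infinity. The closest result to ours is the very recent one of Dong, Ni and Zhang \cite{DNZ}, for a gas at rest at infinity and small $\Kn$. In these works the boundary is compact and there is a single equilibrium at infinity. The steady half-space results are one-dimensional \cite{HW} or assume supersonic condensation \cite{SSZ}, and for a gas at rest above a diffusely reflecting plane the evolution problem is treated in \cite{CCD}. Here we solve a problem with an infinite wall, a sharp edge and two equilibria which need not be close, and we do so uniformly for $0<\Kn<\infty$.

We take the mean free path as the unit of length. Write $x=(x',x_3)$, $\Pi=\{x_3=0\}$ and $\Omega_\pm=\{\pm x_3>0\}$. The hole $S$ is any measurable subset of the disc $D_R=\{x\in\Pi:|x|\le R\}$, so that $\Kn=1/R$. The Maxwellians of the reservoirs and of the wall are
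\[
M_\pm=\frac{\rho_\pm}{(2\pi T_\pm)^{3/2}}e^{-|v|^2/2T_\pm},\qquad
\mu_\pm=\frac{1}{2\pi T_\pm^2}e^{-|v|^2/2T_\pm}.
\]
We set $M=M_\pm$ and $M'=M_\mp$ in $\Omega_\pm$. The collision operator is $Q(F,G)=Q_+(F,G)-\nu(F)G$, with
\[
Q_+(F,G)=\iint|(v-v_*)\cdot\omega|F(v_*')G(v')\,d\omega\,dv_*,\qquad
\nu(F)=2\pi\int|v-v_*|F(v_*)\,dv_*,
\]
where $v'=v-[(v-v_*)\cdot\omega]\omega$ and $v_*'=v+v_*-v'$. For hard spheres $Q_+$ is symmetric. A \emph{solution} is absolutely continuous and satisfies \eqref{bolt} along almost every characteristic segment which avoids $\Sigma$, and its one-sided limits satisfy \eqref{wall}.

Fix $\Lambda\ge1$, as large as desired, and assume $\rho_\pm,T_\pm\in[1/\Lambda,\Lambda]$. Define
\begin{equation}\label{Re}
\delta=|\rho_+-\rho_-|+|T_+-T_-|,\qquad \Rey=\delta R(1+R).
\end{equation}
The laws of Knudsen and Sampson both predict a speed of order $\delta(1+R)$ in the hole, so $\Rey$ is the Reynolds number. We also use
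\[
\ell=1+R,\quad w(x)=\ell+|x|,\quad d(x)=\operatorname{dist}(x,D_R),\quad W(v)=e^{|v|^2/16\Lambda},\quad \jv=\sqrt{1+|v|^2}.
\]
Norms in $v$ are written $|\cdot|_p$, and $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2_v$. Norms in $x$ or in $(x,v)$ are written $\|\cdot\|_p$. Unless indicated, all constants, including those in $\lesssim$, depend \emph{only on $\Lambda$}. We prove three theorems.

\begin{theorem}\label{T1}
There are $\varepsilon_0,c>0$ such that, for every $R>0$, every $S\subset D_R$ and all data with $\Rey\le\varepsilon_0$, the problem \eqref{bolt}--\eqref{far} has a solution $F\ge0$. It satisfies $F-M\in L^2(\R^3\times\R^3)$ and
\begin{equation}\label{decay}
W(v)\,|F(x,v)-M|\lesssim\delta e^{-cd(x)}+\frac{\Rey\,\ell^{1/2}}{\ell+|x|}.
\end{equation}
\end{theorem}

Thus any Knudsen number is allowed if the reservoirs are close, and any two reservoirs are allowed if the hole is small. In the second case the gas near the hole is far from every Maxwellian. Let
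\[
J=\int_S\int v_3F\,dv\,dx',\qquad J_E=\frac12\int_S\int v_3|v|^2F\,dv\,dx'
\]
be the fluxes of mass and energy.

\begin{theorem}\label{T2}
Let $R\le1$, $|S|>0$ and $\Rey\le\varepsilon_0$. For $x\in S$ and $\pm v_3>0$, the solution of Theorem \ref{T1} satisfies $|F-M_\mp|\lesssim\delta R(1+|v|^{-1})W^{-1}$. Consequently
\[
\frac{J}{|S|}=\frac{\rho_-T_-^{1/2}-\rho_+T_+^{1/2}}{\sqrt{2\pi}}+O\Big(\frac{\delta}{\Kn}\Big),\qquad
\frac{J_E}{|S|}=\frac{2(\rho_-T_-^{3/2}-\rho_+T_+^{3/2})}{\sqrt{2\pi}}+O\Big(\frac{\delta}{\Kn}\Big).
\]
In particular, if $J=0$, the pressures $p_\pm=\rho_\pm T_\pm$ obey $p_+/p_-=\sqrt{T_+/T_-}+O(1/\Kn)$.
\end{theorem}

For the opposite limit fix a measurable $S_0\subset D_1$, and let $\mathcal V$ be the space of divergence-free fields in $H^1(\R^3)$ whose trace vanishes on $\Pi\setminus S_0$. The hard-sphere viscosity $\eta$ is defined in \eqref{visc}.

\begin{theorem}\label{T3}
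There is $q_0>0$ with the following property. Let $|q|\le q_0$, $S=RS_0$, $T_\pm=\rho_+=1$ and $\rho_-=1+q/R^2$. As $R\to\infty$, the fields $j_R(y)=R\int vF(Ry,v)\,dv$ converge in $L^2_{\rm loc}(\R^3)$ to the unique solution $u\in\mathcal V$, small in $H^1$, of Heywood's problem
\begin{equation}\label{NS}
\int(\eta\nabla u-u\otimes u):\nabla\phi\,dy=q\int_{S_0}\phi_3\,dy'\qquad\text{for all }\phi\in\mathcal V.
\end{equation}
Moreover $J/R\to\int_{S_0}u_3$. If $S_0=D_1$, this limit equals $q/(3\eta)+O(q^2)$.
\end{theorem}

We do not treat large Reynolds numbers or effusion into a perfect vacuum. The solution comes from a contraction, but we do not claim uniqueness outside the class of decompositions used in Section 5.

There are two main difficulties. The first is at infinity. The entropy production gives, roughly, $\nabla U\in L^2$ for the fluid variables $U$, and hence $U\in L^6$. This cannot close an $L^2$ estimate for a quadratic term. Outside a body the flow decays like $|x|^{-1}$, which leads to the endpoint Lorentz estimates of \cite{DNZ}. An infinite wall absorbs momentum and heat, and we show that it improves the bound to $U\in L^2$ and $w\nabla U\in L^2$, with constants independent of $R$. The proof couples a weighted energy inequality with a duality estimate, whose boundary term is controlled by interpolating between the weighted and the unweighted dissipation at the wall. Estimating the fluid variables with test functions built on elliptic problems, chosen so that the diffusely reflected part drops out of the boundary term, is the method of Esposito, Guo, Kim and Marra \cite{EGKM}. Test functions combining the Stokes problem with the Burnett functions appear in \cite{EGMW,OW}. The passage to $L^\infty$ follows Vidav \cite{Vi} and Guo \cite{Gu}.

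The second difficulty is at the hole. The beam which enters a reservoir is not small, and $M'/\sqrt M$ need not even belong to $L^2_v$. We isolate the beam and use a splitting of Caflisch type \cite{Ca}. One remainder has a weak Gaussian tail and decays exponentially away from the hole. The other solves the linearized equation. The first remainder is of order one for slow molecules, and we control it by an explicit majorant.

Section 2 collects the tools. Sections 3 and 4 solve the linear problem. Theorems \ref{T1} and \ref{T2} are proved in Section 5, and Theorem \ref{T3} in Section 6.

\section{Background}

Write $\nu=\nu(M)$ and
\[
\mathcal KH=2Q_+(M,H)-\nu(H)M,\qquad Kf=\frac{\mathcal K(\sqrt Mf)}{\sqrt M},\qquad L=\nu-K,\qquad
\Gamma(f,h)=\frac{Q(\sqrt Mf,\sqrt Mh)}{\sqrt M}.
\]
Let $\PP$ be the orthogonal projection on $\ker L$, and put $f^\perp=f-\PP f$, $|f|_\nu=|\nu^{1/2}f|_2$, $\|f\|_\nu=\|\nu^{1/2}f\|_2$ and $m=\jv^4$. The following facts are classical \cite{CIP,GPS}. The operator $L$ is self-adjoint, $\nu\sim\jv$, and $\langle Lf,f\rangle\sim|f^\perp|_\nu^2$. The kernel of $K$, and that of $mKm^{-1}$, is bounded by $C|v-v'|^{-1}e^{-|v-v'|^2/C}$. Finally $\PP\Gamma(f,f)=0$ and
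\begin{equation}\label{gam}
|\nu^{-1/2}\Gamma(f,h)|_2\lesssim|f|_\nu|h|_\nu,\qquad |m\nu^{-1}\Gamma(f,h)|_\infty\lesssim|mf|_\infty|mh|_\infty.
\end{equation}
We fix $c>0$ such that $\nu(\min(M_+,M_-))\ge2c\jv$.

An argument which takes place in one half-space will be written in $\Omega_+$ for $M=\mu:=(2\pi)^{-3/2}e^{-|v|^2/2}$. A reflection and a dilation of $v$ reduce the general case to this one, with $L$ multiplied by $\rho_\pm$, which only changes constants. We write
\[
\PP f=\Big(p+u\cdot v+\theta\frac{|v|^2-5}2\Big)\sqrt\mu,\qquad U=(p,u,\theta).
\]
The Burnett functions $\mathcal A=(v\otimes v-\frac13|v|^2I)\sqrt\mu$ and $\mathcal B=\frac12(|v|^2-5)v\sqrt\mu$ are orthogonal to $\ker L$. So are $\hat{\mathcal A}=L^{-1}\mathcal A$ and $\hat{\mathcal B}=L^{-1}\mathcal B$, which are respectively even and odd in $v$. We have $\nu\hat{\mathcal A},\nu\hat{\mathcal B}\in L^2_v$ since $K$ is bounded. By isotropy, for some $\eta,\kappa>0$,
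\begin{equation}\label{visc}
\langle\hat{\mathcal A}_{ij},\mathcal A_{kl}\rangle=\eta(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}),\qquad
\langle\hat{\mathcal B}_i,\mathcal B_j\rangle=\kappa\delta_{ij}.
\end{equation}

For $H=\sqrt Mf$, condition \eqref{wall} reads $f_{\rm in}=P_\gamma f$. Here $P_\gamma f$ is the multiple of $\sqrt M$ obtained by projecting the outgoing trace orthogonally in $L^2(|v_3|dv)$. We write $|\cdot|_\Sigma$ for the $L^2(|v_3|\,dv\,dx')$ norm of outgoing traces on both faces. The linear problem is
\begin{equation}\label{lin}
v\cdot\nabla_xf+Lf=g\ \text{ in }\Omega_\pm,\qquad f_{\rm in}=P_\gamma f\ \text{ on }\Sigma_\pm,\qquad f\text{ has no jump across }S.
\end{equation}
We call a solution \emph{bounded} if $mf,\ m\nu^{-1}g\in L^\infty$. For such a solution and a Lipschitz function $\zeta(x)\ge0$ with compact support or exponential decay, Green's formula gives
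\begin{equation}\label{green}
\int\zeta\langle Lf,f\rangle+\tfrac12|\zeta^{1/2}(1-P_\gamma)f|_\Sigma^2=\int\zeta\langle g,f\rangle+\tfrac12\int\nabla\zeta\cdot\langle vf,f\rangle,
\end{equation}
because the two contributions of $S$ cancel. Note that
\begin{equation}\label{flux}
\langle vf,f\rangle=2pu+O(|U||f^\perp|_\nu+|f^\perp|_\nu^2).
\end{equation}
Throughout, $\zeta_k=\zeta_1(x/k)$ is a smooth cutoff equal to $1$ for $|x|\le k$ and $0$ for $|x|\ge2k$. For $k\ge\ell$ it satisfies $|\nabla\zeta_k|\lesssim w^{-1}\one_{|x|\ge k}$.

Let $t_{\bf b}=x_3/v_3$ and $x_{\bf b}=x-t_{\bf b}v$ if $x_3v_3>0$, and let $t_{\bf b}=\infty$ otherwise. If $\varsigma(x,v)\ge c\jv$, a bounded solution of $v\cdot\nabla_xh+\varsigma h=s$ satisfies
\begin{equation}\label{mild}
h(x,v)=\int_0^{t_{\bf b}}e^{-\int_0^t\varsigma}\,s(x-tv,v)\,dt+\one_{t_{\bf b}<\infty}\,e^{-\int_0^{t_{\bf b}}\varsigma}\,h_{\rm in}(x_{\bf b},v),
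\end{equation}
where $\varsigma$ is integrated along the backward ray. The outgoing traces on $\Pi$ are given by the first term alone. They determine $h_{\rm in}$ through the reflection law on $\Sigma$ and the prescribed jump on $S$. Hence \eqref{mild} is an explicit solution formula.

For a function $H(v)$ we set $\sz H=\inf\{|WH_1|_{8/5}+|WH_2|_\infty:\ H=H_1+H_2\}$.

\begin{lemma}\label{gain}
For $s\in\{1,\frac12,\frac14\}$,
\begin{equation}\label{gain1}
|Q_+(G,H)|\lesssim W^{-s}|W^sG|_\infty|W^sH|_{8/5}.
\end{equation}
Moreover,
\begin{equation}\label{gain2}
|Q_+(G,H)|\lesssim\jv W^{-1}|WG|_\infty\sz H,\qquad|\nu(H)|\lesssim\jv\sz H,\qquad|\mathcal KH|\lesssim W^{-1}\sz H.
\end{equation}
\end{lemma}

\begin{proof}
Carleman's representation is
\[
Q_+(G,H)(v)=2\int_{\mathbf S^2}\int_0^\infty H(v+t\omega)\int_{z\perp\omega}G(v+z)\,dz\;t\,dt\,d\omega.
\]
Write $W^s=e^{b|v|^2}$. The inner integral is at most $C|W^sG|_\infty e^{-b(v\cdot\omega)^2}$, and $|v|^2-|v+t\omega|^2-(v\cdot\omega)^2=-(t+v\cdot\omega)^2$. So $W^s|Q_+|$ is bounded by $C|W^sG|_\infty$ times the integral of $W^s|H|$ against the kernel $t^{-1}e^{-b(t+v\cdot\omega)^2}$, in the measure $t^2dt\,d\omega$. This kernel has norm $O(1)$ in $L^{8/3}$ and $O(\jv)$ in $L^1$. This gives \eqref{gain1} and the first bound in \eqref{gain2}. The second is immediate. For the third, apply \eqref{gain1} to $Q_+(M,H_1)$ and to $Q_+(H_2,M)$.
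\end{proof}

\begin{lemma}\label{hardy}
Let $V\in H^1_{\rm loc}(\overline{\Omega_+})$ and $V/w\in L^2(\Omega_+)$. Then
\begin{equation}\label{H}
\|V/|x|\|_2+\|V\|_6+\sup_{s\ge0}\|V(\cdot,s)/|x'|^{1/2}\|_{L^2(\R^2)}\lesssim\|\nabla V\|_2.
\end{equation}
If $V$ is a vector field, then also $\|\nabla V\|_2\lesssim\|\nabla V+\nabla V^T\|_2$.
\end{lemma}

\begin{proof}
Since $V\nabla\zeta_k\to0$ in $L^2$, we may assume that $V$ has bounded support. The first two bounds are the Hardy and Sobolev inequalities for the even extension of $V$. For $s=0$ the third follows by integrating $\partial_3(|V|^2/|x|)$ and using Hardy's inequality, and for $s>0$ it follows by translation. The last assertion is Korn's second inequality in the half-space, in which a dilation removes the term $\|V\|_2$.
\end{proof}

\begin{lemma}\label{trace}
Put $|h|_*=|v_3\jv^{-1}h|_2$. Then, in $\Omega_+$,
\[
\int_\Pi|h|_*^2\,dx'\lesssim\|h\|_\nu^2+\|\nu^{-1/2}v\cdot\nabla_xh\|_2^2.
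\]
\end{lemma}

\begin{proof}
Integrate $v_3\jv^{-2}\,v\cdot\nabla_x(h^2)$ over $\Omega_+\times\R^3$.
\end{proof}

Finally we recall the $L^2$ theory of the Stokes problem in a half-space \cite[Section IV.3]{Ga}. For $h\in L^2\cap\dot H^{-1}(\Omega_+)$, the problem $-\eta\Delta\phi+\nabla\pi=h$, $\dv\phi=0$, $\phi|_\Pi=0$ has a solution such that $\Phi=(\nabla\phi,\pi)$ obeys $\|\nabla\Phi\|_2\lesssim\|h\|_2$ and $\|\phi/|x|\|_2+\|\Phi\|_2\lesssim\|h\|_{\dot H^{-1}}$. If $h$ is supported in $\{|x|\le2n\}$, Hardy's inequality therefore gives
\begin{equation}\label{stokes}
\|\nabla\Phi\|_2+n^{-1}\big(\|\phi/|x|\|_2+\|\Phi\|_2\big)\lesssim\|h\|_2.
\end{equation}
The same holds for $-\kappa\Delta\phi=h$, $\phi|_\Pi=0$, with $\Phi=\nabla\phi$.

\section{Weighted $L^2$ Estimate}

Choose $\varphi\in C_c^\infty((0,1)^3)$ with $\int\varphi=1$ and $\int y\varphi\,dy=0$. In $\Omega_+$, and symmetrically in $\Omega_-$, define
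\[
\bar U(x)=\int U(x+y)\varphi(y)\,dy.
\]
Let $\bar f\in\ker L$ be the function with coefficients $\bar U$. Derivatives of $\bar U$ are always taken in each half-space separately. We consider sources
\begin{equation}\label{N}
g=g_1+g_2,\qquad\PP g_1=0,\qquad\mathcal N:=\|w\nu^{-1/2}g_1\|_2+\|w^{3/2}\jx^2g_2\|_2<\infty.
\end{equation}
This section is devoted to the following a priori bound.

\begin{proposition}\label{L2}
Let $f$ be a bounded solution of \eqref{lin} with $\|f^\perp\|_\nu+\|U/w\|_2<\infty$, and let $g$ satisfy \eqref{N}. Then
\[
\|f\|_2+\|w(f-\bar f)\|_\nu+\|w\nabla\bar U\|_2+\sup_yw(y)\|f\|_{L^2(B(y,1)\times\R^3)}\lesssim\mathcal N.
\]
\end{proposition}

We prepare the proof with three lemmas, under the hypotheses of the proposition. Put
\[
e(x)=|f^\perp|_\nu+|\nu^{-1/2}g|_2,\qquad w_n=\min(w,n),\qquad Y_n=\|U\|_{L^2(w\le2n)}\qquad(n\ge2\ell).
\]
The weight $\varpi$ is either $1$ or $w_n$, and correspondingly $Y=0$ or $Y=Y_n$. Note that
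\begin{equation}\label{slow}
\varpi(x)\le(1+|x-y|)\,\varpi(y).
\end{equation}

\begin{lemma}\label{moll}
We have
\[
\|\varpi(U-\bar U)\|_2+\|\nabla(\varpi\bar U)\|_2+\Big\|\frac{\varpi U}{w}\Big\|_2+\Big\|\frac{\varpi U}{w^{1/2}\jx}\Big\|_2+\sup_y\varpi(y)\|U\|_{L^2(B(y,1))}\lesssim\|\varpi e\|_2+Y.
\]
This lemma only uses the equation in $\Omega_\pm$ and the conditions $e,\,U/w\in L^2$.
\end{lemma}

\begin{proof}
Take the scalar product of the equation with $v_i\sqrt\mu$, $(v_iv_j-\delta_{ij})\sqrt\mu$ and $\mathcal B_i$. The term $v\cdot\nabla_x\PP f$ yields $\partial_ip$, $\partial_iu_j+\partial_ju_i$ and $\frac52\partial_i\theta$ respectively. Hence
\[
\mathcal EU:=(\nabla p,\nabla u+\nabla u^T,\nabla\theta)=h_0+\dv h_1,\qquad|h_0|+|h_1|\lesssim e.
\]
Let $\mathcal Q=j+(0,1)^3$ and $\mathcal Q^*=j+(0,2)^3$, with $j\in\mathbf Z^3$, $j_3\ge0$. The Ne\v cas inequality and Korn's inequality in $L^2$ \cite{ACGK} state that
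\[
\inf_{\mathcal EZ=0}\|U-Z\|_{L^2(\mathcal Q^*)}\lesssim\|\mathcal EU\|_{H^{-1}(\mathcal Q^*)}.
\]
The right side is at most $C\|e\|_{L^2(\mathcal Q^*)}$. Every such $Z$ is affine, so $\bar Z=Z$. Therefore
\[
\|U-\bar U\|_{L^2(\mathcal Q)}+\|\mathcal E\bar U\|_{L^2(\mathcal Q)}\lesssim\|e\|_{L^2(\mathcal Q^*)}.
\]
Summing the squares with the weight $\varpi^2$ gives $\|\varpi(U-\bar U)\|_2+\|\varpi\mathcal E\bar U\|_2\lesssim\|\varpi e\|_2$. Since $\|\bar U\nabla\varpi\|_2\lesssim Y$, all the remaining bounds follow from Lemma \ref{hardy} applied to $\varpi\bar U$.
\end{proof}

The pressure is controlled without a derivative.

\begin{lemma}\label{press}
We have $\|\varpi p\|_2\lesssim\|\varpi f^\perp\|_2+\|\varpi\jx^2g_2\|_2$.
\end{lemma}

\begin{proof}
The momentum equation is $\nabla p+\dv\tau=b$, with $\tau=\langle v\otimes v\sqrt\mu,f^\perp\rangle$ and $b=\langle g_2,v\sqrt\mu\rangle$. We use an inverse of the divergence of Bogovskii type. Let $a_0$ be a smooth function on $\mathbf S^2$, of integral one and supported in $\{\omega_3>1/2\}$. For $h\in C_c^\infty(\Omega_+)$, let $V$ be the convolution of $h$ with $y|y|^{-3}a_0(y/|y|)$. Then $\dv V=h$, $V$ vanishes near $\Pi$, and $V=O(|x|^{-2})$.

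The map $h\mapsto\nabla V$ is a Calder\'on--Zygmund operator, so it is bounded in $L^2$ with any Muckenhoupt $A_2$ weight \cite{CF}. The weights $1$ and $w^{-2}$ belong to $A_2(\R^3)$, the latter uniformly in $\ell$ by scaling. Since $w_n^{-2}\sim w^{-2}+n^{-2}$, we get $\|\nabla V/\varpi\|_2\lesssim\|h/\varpi\|_2$. As $\varpi$ is non-decreasing in $x_3$,
\[
\frac{|V|}{\varpi}(x)\le\int_0^{x_3}\frac{|\partial_3V|}{\varpi}(x',s)\,ds,\qquad\text{whence}\qquad\Big\|\frac{V}{\varpi\jx^2}\Big\|_2\lesssim\Big\|\frac h\varpi\Big\|_2.
\]
Test the momentum equation with $\zeta_kV$. The terms containing $\nabla\zeta_k$ tend to zero, because $V$, $p/w$ and $\tau$ belong to $L^2$. We obtain $\int ph=-\int\tau:\nabla V-\int b\cdot V$, and the lemma follows by duality.
\end{proof}

The next lemma is where the infinite wall is used.

\begin{lemma}\label{dual}
We have $Y_n\lesssim\mathcal N+\ell\|e\|_2+\|p\|_2+|w_n^{1/2}(1-P_\gamma)f|_\Sigma$.
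\end{lemma}

\begin{proof}
\step1 Test functions. To estimate $u$, take $h=u\one_{w\le2n}$, solve the Stokes problem as in \eqref{stokes}, and set
\[
\psi=(v\cdot\phi-\pi)\sqrt\mu+\hat{\mathcal A}_{ij}\partial_j\phi_i.
\]
Since $\dv\phi=0$,
\[
-v\cdot\nabla_x\psi+L\psi=v\cdot\nabla\pi\sqrt\mu-v_k\hat{\mathcal A}_{ij}\partial_{jk}\phi_i.
\]
By parity and \eqref{visc}, the scalar product of this function with $\PP f$ is $u\cdot(\nabla\pi-\eta\Delta\phi)=|h|^2$.

To estimate $\theta$, take $h=\theta\one_{w\le2n}$, solve $-\kappa\Delta\phi=h$, $\phi|_\Pi=0$, and set
\[
\psi=\tfrac12(|v|^2-5)\sqrt\mu\,\phi+\hat{\mathcal B}\cdot\nabla\phi.
\]
Now $-v\cdot\nabla_x\psi+L\psi=-v_k\hat{\mathcal B}_j\partial_{jk}\phi$, whose scalar product with $\PP f$ is again $h^2$.

In both cases we have, on $\Pi$,
\begin{equation}\label{onPi}
|\jv\psi|_2\lesssim|\Phi|,\qquad\int v_3\sqrt\mu\,\psi\,dv=0.
\end{equation}
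The second property holds in the first case because $\psi$ is even on $\Pi$, and in the second because $\hat{\mathcal B}\perp\ker L$.

In both cases also $|\langle vf,\psi\rangle|\lesssim(|p|+|f^\perp|_2)|\phi|+|f|_2|\Phi|$. The functions $p$, $f^\perp$, $\phi/w$, $f/w$ and $\Phi$ are in $L^2$. So we may test the equation in $\Omega_+$ with $\zeta_k\psi$ and let $k\to\infty$. This gives
\begin{equation}\label{weak}
\|h\|_2^2\le C\|f^\perp\|_2\|\nabla\Phi\|_2+\Big|\int_{\Omega_+}\langle g,\psi\rangle\Big|+\Big|\int_\Pi\int v_3f\psi\Big|.
\end{equation}

\step2 The source. Since $\PP g_1=0$, Hardy's inequality and \eqref{stokes} give
\[
\int|\langle g_1,\psi\rangle|\lesssim\mathcal N\|\Phi/w\|_2\lesssim\mathcal N\|h\|_2.
\]
By \eqref{H}, the norm of $\Phi/|x'|^{1/2}$ in $L^2(dx')$ is $O(\|h\|_2)$ on every horizontal plane. As $\phi$ vanishes on $\Pi$, that of $\phi/|x'|^{1/2}$ is $O(x_3\|h\|_2)$. Thus
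\[
\int|\langle g_2,\psi\rangle|\lesssim\|w^{1/2}\jx^2g_2\|_2\,\Big\|\frac{|\phi|+|\Phi|}{w^{1/2}\jx^2}\Big\|_2\lesssim\mathcal N\|h\|_2.
\]

\step3 The boundary. On $\Sigma$, $f$ is the sum of $P_\gamma f$, defined for all $v$, and of $(1-P_\gamma)f$, defined for outgoing $v$. The first part does not contribute, by \eqref{onPi}. Since $w_n^{-1}\le|x'|^{-1}+n^{-1}$ on $\Pi$, \eqref{H} and \eqref{stokes} give
\[
\int_\Pi\frac{|\Phi|^2}{w_n}\lesssim\|\nabla\Phi\|_2^2+\frac1n\|\Phi\|_2\|\nabla\Phi\|_2\lesssim\|h\|_2^2.
\]
The contribution of $\Sigma$ is therefore at most $C|w_n^{1/2}(1-P_\gamma)f|_\Sigma\|h\|_2$.

For $S$, observe that $v\cdot\nabla_x(f-\bar f)=g-Lf-v\cdot\nabla_x\bar f$. Lemma \ref{trace} and Lemma \ref{moll}, with $\varpi=1$, yield
\begin{equation}\label{tr}
\int_\Pi|f-\bar f|_*^2\,dx'\lesssim\|e\|_2^2.
\end{equation}
Since $|x'|\le\ell$ on $S$, \eqref{H} gives $\|\bar U\|_{L^2(S)}\lesssim\ell^{1/2}\|e\|_2$ and $\|\Phi\|_{L^2(S)}\lesssim\ell^{1/2}\|h\|_2$. So $S$ contributes at most $C\int_S|f|_*|\Phi|\lesssim\ell\|e\|_2\|h\|_2$. Inserting these bounds in \eqref{weak} proves the lemma.
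\end{proof}

\begin{proof}[Proof of Proposition \ref{L2}]
Use \eqref{green} with $\zeta=\varpi^2\zeta_k$. The term containing $\nabla\zeta_k$ tends to zero by \eqref{flux}, because $p\in L^2$ by Lemma \ref{press}. Hence
\begin{equation}\label{en}
\mathcal D_\varpi^2:=\|\varpi f^\perp\|_\nu^2+|\varpi(1-P_\gamma)f|_\Sigma^2\lesssim\int\varpi^2|\langle g,f^\perp\rangle|+\int\varpi^2|g_2|_2|U|+\int\varpi|\nabla\varpi||\langle vf,f\rangle|.
\end{equation}

\step1 The case $\varpi=1$. Since $w\ge\ell$, we have $\|\nu^{-1/2}g\|_2+\|w^{1/2}\jx^2g_2\|_2\lesssim\mathcal N/\ell$, and so $\|e\|_2\lesssim\mathcal D_1+\mathcal N/\ell$. By Lemma \ref{moll}, \eqref{en} gives $\mathcal D_1^2\lesssim\ell^{-1}\mathcal N(\mathcal D_1+\|e\|_2)$. Together with Lemma \ref{press},
\begin{equation}\label{unw}
\mathcal D_1+\|e\|_2+\|p\|_2\lesssim\mathcal N/\ell.
\end{equation}

\step2 The case $\varpi=w_n$. Write $\mathcal D=\mathcal D_{w_n}$. We have $\|w_ne\|_2+\|w_np\|_2\lesssim\mathcal D+\mathcal N$. The second integral in \eqref{en} is at most
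\[
\|w^{3/2}\jx g_2\|_2\,\Big\|\frac{w_nU}{w^{1/2}\jx}\Big\|_2\lesssim\mathcal N(\mathcal D+\mathcal N+Y_n).
\]
By \eqref{flux}, the third is at most $C(\|w_np\|_2+\mathcal D)(Y_n+\mathcal D_1)$. Hence $\mathcal D\lesssim\mathcal N+Y_n$. On the other hand, Lemma \ref{dual}, \eqref{unw} and the Cauchy--Schwarz inequality on $\Sigma$ give
\[
Y_n\lesssim\mathcal N+\mathcal D_1^{1/2}\mathcal D^{1/2}\lesssim\mathcal N+\mathcal N^{1/2}\mathcal D^{1/2}.
\]
Since $Y_n$ is finite, $\mathcal D+Y_n\lesssim\mathcal N$ uniformly in $n$. Apply Lemma \ref{moll} once more and let $n\to\infty$.
\end{proof}

\section{$L^\infty$ Estimate and the Linear Problem}

Let $X$ be the Banach space with norm
\[
\tn f=\|f\|_2+\|w(f-\bar f)\|_\nu+\|w\nabla\bar U\|_2+\|wmf\|_\infty.
\]

\begin{proposition}\label{linear}
If $g$ satisfies \eqref{N} and $wm\nu^{-1}g\in L^\infty$, then \eqref{lin} has a unique solution $f\in X$, and
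\[
\tn f\lesssim\mathcal N+\|wm\nu^{-1}g\|_\infty.
\]
Moreover, for every $f\in X$,
\begin{equation}\label{quad}
\|w\nu^{-1/2}\Gamma(f,f)\|_2+\|wm\nu^{-1}\Gamma(f,f)\|_\infty\lesssim\ell^{-1/2}\tn f^2.
\end{equation}
\end{proposition}

For $\lambda\ge0$, let $\mathcal T_\lambda$ be the solution operator \eqref{mild} with $\varsigma=\lambda+\nu$ and the boundary conditions of \eqref{lin}. By \eqref{slow},
\begin{equation}\label{Tinf}
\|\varpi m\mathcal T_\lambda s\|_\infty\lesssim\|\varpi m(\lambda+\nu)^{-1}s\|_\infty.
\end{equation}

\begin{lemma}\label{Linf}
If $f$ is a bounded solution of \eqref{lin} with $L$ replaced by $L+\lambda$, then, uniformly in $\lambda\ge0$,
\[
\|\varpi mf\|_\infty\lesssim\|\varpi m\nu^{-1}g\|_\infty+\sup_y\varpi(y)\|f\|_{L^2(B(y,1)\times\R^3)}.
\]
\end{lemma}

\begin{proof}
Denote the three terms, in order, by $\mathfrak m$, $\mathfrak g$ and $\mathfrak l$. We have $f=\mathcal T_\lambda(Kf+g)$. For every $\epsilon>0$, the bound on the kernel gives
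\[
|m\nu^{-1}Kf|_\infty\le\epsilon|mf|_\infty+C_\epsilon|f|_1.
\]
Indeed, $\nu^{-1}$ is small for large $v$, and for bounded $v$ the kernel is bounded outside a small ball $|v-v'|\le\epsilon'$, on which its integral is small. So by \eqref{Tinf},
\[
\mathfrak m\lesssim\mathfrak g+\sup_x\varpi|f|_1\lesssim\mathfrak g+\sup_x\varpi|\mathcal T_\lambda Kf|_1.
\]
The reflected term in \eqref{mild} is bounded by $C\sqrt Me^{-2c\jv t_{\bf b}}$ times the $L^1_v$ norm of the outgoing trace at $x_{\bf b}$. Using \eqref{slow} we deduce
\[
\sup_x\varpi|\mathcal T_\lambda Kf|_1\lesssim\sup_x\int_0^\infty\!\!\int e^{-c\jv t}(\varpi|Kf|)(x-tv,v)\,dv\,dt.
\]
The part $t\le s$ is $O(s\mathfrak m)$. For $t>s$ we use $|Kf|\lesssim|f|_2$ and the change of variables $y=x-tv$. This part is at most
\[
C\int_s^\infty t^{-3}\,dt\int e^{-c|x-y|}\varpi(y)|f(y,\cdot)|_2\,dy\lesssim s^{-2}\mathfrak l.
\]
As $\mathfrak m$ is finite, a small $s$ completes the proof.
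\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
\step1 The penalized problem. Green's formula with the weight $e^{-\epsilon|x|}$, $\epsilon\to0$, gives $\|(\lambda+\nu)^{1/2}\mathcal T_\lambda s\|_2\lesssim\|(\lambda+\nu)^{-1/2}s\|_2$. With \eqref{Tinf}, this shows that for large $\lambda$ the operator $\mathcal T_\lambda K$ is a contraction for the norm $\|f\|_\nu+\|mf\|_\infty$. So \eqref{lin}, with $L+\lambda$ in place of $L$, is then solvable for every $g$ with $\|\nu^{-1/2}g\|_2+\|m\nu^{-1}g\|_\infty<\infty$. For every $\lambda\ge\lambda_0>0$, \eqref{green} and Lemma \ref{Linf} give the a priori bound
\[
\|f\|_\nu+\|mf\|_\infty\le C_{\lambda_0}\big(\|\nu^{-1/2}g\|_2+\|m\nu^{-1}g\|_\infty\big).
\]
The method of continuity yields a solution $f_\lambda$ for all $\lambda>0$.

\step2 The limit $\lambda\to0$. Let $\lambda\le1$. Apply \eqref{green}, and Lemma \ref{moll} with $\varpi=1$ and the source $g-\lambda f_\lambda$. We obtain
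\[
\lambda\|f_\lambda\|_2^2+\|f_\lambda^\perp\|_\nu^2\lesssim\mathcal N\big(\|f_\lambda^\perp\|_\nu+\mathcal N+\lambda\|f_\lambda\|_2\big).
\]
Thus the left side is $O(\mathcal N^2)$. By Lemmas \ref{moll} and \ref{Linf}, $\|U_\lambda/w\|_2$ and $\|mf_\lambda\|_\infty$ are bounded as well. A weak-$*$ limit point $f$ solves $f=\mathcal T_0(Kf+g)$ and meets the hypotheses of Proposition \ref{L2}. That proposition and Lemma \ref{Linf}, with $\varpi=w_n$ and $n\to\infty$, give the estimate and the uniqueness.

\step3 The quadratic term. By \eqref{H}, $\|w\bar U\|_6\lesssim\tn f$. Hence $\|\bar U\|_3\le\|\bar U\|_2^{1/2}\|\bar U\|_6^{1/2}\lesssim\ell^{-1/2}\tn f$. Also $\sup_x|f-\bar f|_\nu\lesssim\|mf\|_\infty\le\ell^{-1}\tn f$. By \eqref{gam},
\[
\|w\nu^{-1/2}\Gamma(f,f)\|_2\lesssim\|w\bar U\|_6\|\bar U\|_3+\|mf\|_\infty\|w(f-\bar f)\|_\nu\lesssim\ell^{-1/2}\tn f^2.
\]
The $L^\infty$ bound in \eqref{quad} follows directly from \eqref{gam}.
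\end{proof}

\section{Existence, Non-Negativity and Knudsen Law}

If $\delta=0$ we take $F=M$. Assume $\delta>0$ and $\Rey\le1$. Put
\[
r=\min(1,R),\qquad\sigma(v)=\min\Big(1,\frac{R\jv}{|v|}\Big),\qquad a(x)=\Big(\frac R{R+|x|}\Big)^{5/4}.
\]
Then $\delta r\le\Rey$, $\delta r\ell^2\le2\Rey$ and $r\le\sigma\le2r(1+|v|^{-1}\one_{|v|\le1})$. The beam is
\[
B=\one_E\,(M'-M)\,e^{-\nu t_{\bf b}},\qquad E=\{(x,v):x_3v_3>0,\ x_{\bf b}\in S\}.
\]
The sum $M+B$ is a convex combination of $M_+$ and $M_-$, so $\nu(M+B)\ge2c\jv$. It satisfies \eqref{wall} and has no jump across $S$. By the choice of $W$,
\[
|M'-M|+|\sqrt{M'}-\sqrt M|\lesssim\delta W^{-2},\qquad|B|\lesssim\delta e^{-cd}\one_EW^{-2}.
\]
For fixed $x$, the set $E$ is a cone of solid angle $O(R^2/(R+|x|)^2)$. Therefore
\begin{equation}\label{sizes}
\sz{\one_EW^{-2}}\lesssim a,\qquad\sz{\sigma W^{-1}}\lesssim r.
\end{equation}

Let $A\ge1$ be a constant to be chosen, and let $\chi$ be the indicator function of the set $\{|v|\le A,\ r+|x|\ge1/A\}$. On this set $a\le Ar$. We look for
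\[
F=M+N+H,\qquad N=B+G,\qquad H=\sqrt Mf,
\]
where $f$ solves \eqref{lin} with
\begin{equation}\label{eqf}
g_1=\Gamma(f,f),\qquad g_2=M^{-1/2}\chi\mathcal KN,
\end{equation}
and $G$ solves
\begin{equation}\label{eqG}
\begin{aligned}
&v\cdot\nabla_xG+\nu(M+B)G=\mathcal S,\\
&\mathcal S:=(1-\chi)\mathcal KN+Q_+(N,N+2H)-\nu(B)B-\nu(G+H)N-\nu(N)H.
\end{aligned}
\end{equation}
For $G$ we impose \eqref{wall} on $\Sigma$ and the jump
\begin{equation}\label{jump}
G_{\rm in}=G_{\rm out}+(\sqrt{M'}-\sqrt M)f\qquad\text{on }S,
\end{equation}
where $M$ and $M'$ refer to the side into which $v$ points. Since $v\cdot\nabla_xB=-\nu B$, adding the equations shows that $F$ satisfies \eqref{bolt} in $\Omega_\pm$. It satisfies \eqref{wall}, and by \eqref{jump} it has no jump across $S$.

\begin{lemma}\label{major}
Consider $v\cdot\nabla_xG+\nu(M+B)G=s$, with \eqref{wall} on $\Sigma$ and $G_{\rm in}=G_{\rm out}+b$ on $S$. The following bounds hold with constants independent of $A$.
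\begin{enumerate}
\item[(i)] If $b=0$ and $|s|\le e^{-cd}W^{-1}\big(\jv a+\jv\sigma+Ar(1-\chi)\big)$, then $|G|\lesssim e^{-cd}\sigma W^{-1}$.
\item[(ii)] If $|b|\le W^{-2}$ and $|s|\le\jv e^{-cd}\one_EW^{-2}$, then $|G|\lesssim e^{-cd}\one_EW^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use \eqref{mild} and the inequality $e^{-2c\jv t}e^{-cd(x-tv)}\le e^{-c\jv t}e^{-cd(x)}$.

For (i) we claim that
\[
\int_0^\infty e^{-c\jv t}\big(\jv a+\jv\sigma+Ar(1-\chi)\big)(x-tv,v)\,dt\lesssim\sigma(v).
\]
For the first term this holds because $a\le1$ and the integral of $a$ along any line, with respect to arc length, is $O(R)$. It is clear for the second. For the third, the region $|v|>A$ contributes $O(r)$. The ball $r+|x|<1/A$ is non-empty only if $Ar<1$, and then it contributes at most $CAr\min(1,(A|v|)^{-1})\lesssim\min(1,r/|v|)\le\sigma$. This proves the claim.

Thus the first term of \eqref{mild}, and hence each outgoing trace, is $O(e^{-cd}\sigma W^{-1})$. Transmission through $S$ preserves this bound. So does reflection, since $\mu_\pm\int|v_3'|\sigma W^{-1}dv'\lesssim rW^{-1}\le\sigma W^{-1}$.

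In case (ii) the outgoing traces vanish, and $\one_E$ is constant along each characteristic in $\Omega_\pm$. The bound follows at once.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For constants $\beta,\beta'\ge1$ to be chosen, define the majorant
\[
\Theta=\delta e^{-cd}\big(\Rey^{1/2}\one_EW^{-2}+\beta\sigma W^{-1}\big)
\]
and the norm
\[
\|(G,f)\|_*=\max\Big\{\Big\|\frac G\Theta\Big\|_\infty,\ \frac{\tn f}{\beta'\Rey\,\ell^{1/2}}\Big\}.
\]
Given $(G,f)$, let $f^\sharp$ solve \eqref{lin} with the source \eqref{eqf}. Then let $G^\sharp$ solve \eqref{eqG} with $\mathcal S$ computed from $(G,f)$, and with $f^\sharp$ in the jump \eqref{jump}. We show that $\Psi(G,f)=(G^\sharp,f^\sharp)$ maps the unit ball into the ball of radius $1/10$.

In Steps 1--3 the constants in $\lesssim$ do not depend on $A,\beta,\beta'$. The symbol $o(1)$ denotes a quantity which tends to zero with $\Rey$, for fixed $\Lambda,A,\beta,\beta'$, uniformly in all other parameters. We take $\Rey$ so small that these quantities are at most $1$. On the unit ball, by \eqref{sizes},
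\begin{equation}\label{ball}
\sz N\lesssim\delta e^{-cd}(a+\beta r),\qquad|WH|_\infty\lesssim\beta'\Rey,\qquad\sz{G+H}\lesssim\delta\Rey^{1/2}a+(\beta+\beta')\Rey.
\end{equation}

\step1 Estimate of $f^\sharp$. By \eqref{gain2} and \eqref{ball}, and since $a\le Ar$ where $\chi=1$,
\begin{equation}\label{g2}
|g_2|\le C_A\beta\delta r\,e^{-cd}\one_{|v|\le A}.
\end{equation}
We have $w\le2\ell+d$ and $|x_3|\le d$, and the set $\{d\le t\}$ has volume $O((\ell+t)^2t)$. Hence $\|w^{3/2}\jx^2e^{-cd}\|_2+\|we^{-cd}\|_\infty\lesssim\ell^{5/2}$. Proposition \ref{linear} and $\delta r\ell^2\le2\Rey$ give
\begin{equation}\label{fsharp}
\tn{f^\sharp}\le\big(C_A\beta+C\beta'^2\Rey\big)\Rey\,\ell^{1/2}.
\end{equation}

\step2 Estimate of the source. We claim that
\begin{equation}\label{S}
|\mathcal S|\lesssim\delta e^{-cd}W^{-1}\big(\jv a+\beta r(1-\chi)\big)+o(1)\jv\Theta.
\end{equation}
The term $(1-\chi)\mathcal KN$ obeys \eqref{S} by \eqref{gain2} and \eqref{ball}. Since $r\le\sigma$, so does every term bounded by $o(1)\jv W^{-1}\delta e^{-cd}(a+\beta r)$. This covers $\nu(N)H$.

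Next, $|\nu(B)B|\lesssim\delta^2e^{-cd}\jv aW^{-1}$, and $|\nu(G+H)G|\le o(1)\jv\Theta$. Because $|B|\lesssim\Rey^{-1/2}\Theta$, the last bound in \eqref{ball} gives
\[
|\nu(G+H)B|\lesssim\delta^2e^{-cd}\jv aW^{-1}+(\beta+\beta')\Rey^{1/2}\jv\Theta.
\]
As $\delta\lesssim1$, all the loss terms obey \eqref{S}.

For the gain term we write $|N|\lesssim n=n_1+n_2+n_3$, where
\[
n_1=\delta e^{-cd}\one_EW^{-2},\qquad n_2=\beta\delta e^{-cd}\sigma W^{-1}\one_{|v|>\sqrt r},\qquad n_3=\beta\delta e^{-cd}\sigma W^{-1}\one_{|v|\le\sqrt r}.
\]
These functions satisfy $\sz n\lesssim\delta e^{-cd}(a+\beta r)$ and
\[
|Wn|_\infty\lesssim\beta\delta,\qquad|Wn_2|_\infty\lesssim\beta\delta r^{1/2}=o(1),\qquad|Wn_3|_{8/5}\lesssim\beta\delta e^{-cd}r^{23/16}.
\]
The symmetry of $Q_+$ gives
\[
|Q_+(N,N+2H)|\lesssim Q_+(n_1,n_1)+Q_+(n_2+|H|,n)+Q_+(n,n_3).
\]
By Lemma \ref{gain}, the three terms are bounded, up to constants, by
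\[
\delta^2e^{-cd}\jv aW^{-1},\qquad o(1)\jv W^{-1}\sz n,\qquad\beta\delta r^{7/16}\,\Theta.
\]
Since $\delta r^{7/16}\lesssim\Rey^{7/16}$, \eqref{S} follows.

\step3 The fixed point. By \eqref{fsharp}, the jump in \eqref{jump} is at most $o(1)\delta\Rey^{1/2}W^{-2}$. Lemma \ref{major} and \eqref{S} therefore give
\[
|G^\sharp|\le C\big(\beta^{-1}+A^{-1}+o(1)\big)\Theta.
\]
Choose $A$ and $\beta$ large, then $\beta'\ge20C_A\beta$, and finally $\Rey$ small. Then $\|\Psi\|_*\le1/10$ on the unit ball.

The map $\Psi$ is a polynomial of degree two. From its values at $z$, $-z$ and $0$, its linear part is bounded by $1/10$ and its quadratic part by $1/5$ on the unit ball. By polarization the associated symmetric bilinear map has norm at most $2/5$. So $\Psi$ is Lipschitz on the unit ball with constant $1/10+4/5<1$, and it has a unique fixed point there. The corresponding $F$ is a solution, $F-M\in L^2$, and \eqref{decay} holds. This implies \eqref{far}.

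\step4 Non-negativity. From now on $A,\beta,\beta'$ are fixed. Since $\delta\sigma\le\Rey\jv/|v|$,
\[
|F-(M+B)|\le o(1)(1+|v|^{-1})W^{-1}.
\]
This has three consequences for small $\Rey$. First, $\nu(F)\ge c\jv$. Second, the outgoing mass flux at the wall is positive, so $F_{\rm in}\ge0$ on $\Sigma$. Third, since $M+B\ge\min(M_+,M_-)$, the function $F$ can be negative only for $v$ in a set $Z$, independent of $x$, with $|\one_ZW^{-1/4}|_{8/5}=o(1)$.

Let $F^-=\max(-F,0)$ and $\mathfrak n=\|W^{1/2}F^-\|_\infty$, which is finite because $|F|\lesssim W^{-1}$. We have $Q_+(F,F)\ge-2Q_+(|F|,F^-)$. Apply \eqref{gain1} with $s=1/2$ to $Q_+(F^-,|F|)$, and with $s=1/4$ to $Q_+(|F|,F^-)$. This gives
\[
Q_+(|F|,F^-)\lesssim\mathfrak n\,W^{-1/2}\min\big(1,o(1)W^{1/4}\big).
\]
Now integrate $v\cdot\nabla_xF+\nu(F)F=Q_+(F,F)$ along the backward ray, through $S$ if necessary, up to the wall or to infinity. We find
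\[
\mathfrak n\lesssim\mathfrak n\sup_v\jv^{-1}\min\big(1,o(1)W^{1/4}\big)=o(1)\,\mathfrak n.
\]
Hence $\mathfrak n=0$ if $\varepsilon_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For $x\in S$ and $\pm v_3>0$, the value $F(x,v)$ is the outgoing trace from $\Omega_\mp$. On that side $M=M_\mp$, and the characteristic does not belong to $E$. Thus $B=0$ there, and
\[
|F-M_\mp|\le|G|+|H|\lesssim(\delta\sigma+\Rey)W^{-1}\lesssim\delta R(1+|v|^{-1})W^{-1}.
\]
The formulas for the fluxes follow by integration, since
\[
\int_{v_3>0}v_3M_\pm\,dv=\frac{\rho_\pm T_\pm^{1/2}}{\sqrt{2\pi}},\qquad\frac12\int_{v_3>0}v_3|v|^2M_\pm\,dv=\frac{2\rho_\pm T_\pm^{3/2}}{\sqrt{2\pi}}.
\]
If $J=0$, then $\rho_+T_+^{1/2}/(\rho_-T_-^{1/2})=1+O(R)$, which is the last assertion.
\end{proof}

\section{Hydrodynamic Limit and Sampson Law}

\begin{proof}[Proof of Theorem \ref{T3}]
We take $\Lambda=2$ and $R\ge1$. Then $\delta=|q|R^{-2}$ and $\Rey\le2|q|$, so Theorem \ref{T1} applies for small $q_0$. In this proof $L$ and $\Gamma$ are the operators associated with $\mu$. Those associated with $M_\pm=\rho_\pm\mu$ are $\rho_\pm L$ and $\sqrt{\rho_\pm}\,\Gamma$.

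\step1 Compactness. The construction gives $\tn f+\mathcal N\lesssim|q|R^{1/2}$ and $|N|\lesssim\delta e^{-cd}W^{-1}$. Set $f^R(y,v)=Rf(Ry,v)$, and rescale $\bar f$ and $\bar U$ in the same way. Since $w\ge R$,
\begin{equation}\label{scaled}
\|\bar U^R\|_{H^1(\Omega_\pm)}+R\|f^R-\bar f^R\|_\nu\lesssim|q|.
\end{equation}
Along a subsequence, $\bar U^R$ converges weakly in $H^1(\Omega_\pm)$, and strongly in $L^2$ on bounded sets, to a limit $(p,u,\theta)$. Then $f^R$ converges in $L^2_{\rm loc}(\R^3;L^2_\nu)$ to the function $f^0\in\ker L$ with these coefficients. As $R\delta\to0$, we get $j_R\to u$ in $L^2_{\rm loc}$. Conservation of mass gives $\dv u=0$ in $\Omega_\pm$.

By \eqref{tr} and \eqref{unw}, on both sides of the plane,
\[
\int_\Pi|f^R-\bar f^R|_*^2\,dy'\lesssim q^2/R.
\]
On the wall the incoming part of $f^R$ is a multiple of $\sqrt\mu$. The functions $\sqrt\mu$, $v_i\sqrt\mu$ and $|v|^2\sqrt\mu$ are linearly independent on each half-space of velocities, so $|\bar u^R|\lesssim|f^R-\bar f^R|_*$ there. On $S_0$ the function $f^R$ has no jump, so the jump of $\bar U^R$ tends to zero in $L^2(S_0)$. Hence $u\in\mathcal V$, and $\|u\|_{H^1}\lesssim|q|$.

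\step2 The stress. By \eqref{scaled}, $\tau^R=R\langle\mathcal A,f^R\rangle$ is bounded in $L^2(\R^3)$. Testing the equation of $f$ with $\hat{\mathcal A}$ gives, in $\Omega_\pm$,
\[
\rho_\pm\tau^R=-\partial_{y_k}\langle v_k\hat{\mathcal A},f^R\rangle+\sqrt{\rho_\pm}\,\langle\hat{\mathcal A},\Gamma(f^R,f^R)\rangle+R^2\langle\hat{\mathcal A},g_2(Ry,\cdot)\rangle.
\]
By \eqref{g2}, the last term is $O(e^{-cR|y_3|})$. By \eqref{gam}, the second term converges in $L^1_{\rm loc}$. We evaluate its limit with the identity $\Gamma(f^0,f^0)=\frac12L((f^0)^2/\sqrt\mu)$, valid on $\ker L$ \cite{BGL}, and the limit of the first term with \eqref{visc}. It follows that, weakly in $L^2(\R^3)$,
\[
\tau^R\rightharpoonup-\eta(\nabla u+\nabla u^T)+u\otimes u-\tfrac13|u|^2I.
\]

\step3 The pressure drop. Let $\phi\in H^1(\R^3)$ have compact support and zero trace on $\Pi\setminus S_0$. Test the conservation of momentum for $F(R\,\cdot,v)$ with $\phi$ in each half-space. The boundary terms vanish on the wall and cancel on the hole. The Maxwellians contribute
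\[
\sum_\pm\rho_\pm\int_{\Omega_\pm}\dv\phi=(\rho_--\rho_+)\int_{S_0}\phi_3.
\]
Therefore
\[
q\int_{S_0}\phi_3\,dy'+R^2\int\Big(\int v\otimes v\,(N+H)(Ry,v)\,dv\Big):\nabla\phi\,dy=0.
\]
The inner integral belongs to $L^2(\R^3)$, so a cutoff extends this identity to all $\phi\in\mathcal V$. For such $\phi$, the contribution of $H$ is $\sum_\pm\sqrt{\rho_\pm}\int_{\Omega_\pm}\tau^R:\nabla\phi$. That of $N$ is at most $C\|e^{-cd(R\,\cdot)}\|_2\|\nabla\phi\|_2=O(R^{-1/2})$. Passing to the limit, and using $\int\nabla u^T:\nabla\phi=0$, we obtain \eqref{NS}.

If $u_1,u_2\in\mathcal V$ both solve \eqref{NS}, their difference $z$ satisfies
\[
\eta\|\nabla z\|_2^2\lesssim(\|u_1\|_3+\|u_2\|_3)\|\nabla z\|_2^2.
\]
So solutions which are small in $H^1$ are unique, and the whole family converges.

\step4 The flux. There is no mass flux through the wall. Hence, with the cutoff $\zeta_1$ of Section 2,
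\[
\frac JR=-\int_{\Omega_+}j_R\cdot\nabla\zeta_1\ \longrightarrow\ -\int_{\Omega_+}u\cdot\nabla\zeta_1=\int_{S_0}u_3.
\]
For $S_0=D_1$, Sampson's explicit Stokes flow $u^S$ with unit viscosity and unit pressure drop \cite{Sa,HB} belongs to $\mathcal V$. It has flux $1/3$ and satisfies $\int\nabla u^S:\nabla\phi=\int_{S_0}\phi_3$ for all $\phi\in\mathcal V$. Take $\phi=u$ here and $\phi=u^S$ in \eqref{NS}. This gives
\[
\eta\int_{S_0}u_3=\frac q3+\int u\otimes u:\nabla u^S=\frac q3+O(q^2),
\]
which completes the proof.
\end{proof}

\end{document}
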